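\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbf{C}}\def\R{\mathbf{R}}\def\Q{\mathbf{Q}}\def\P{\mathbb{P}}
\def\Aut{\mathsf{Aut}}\def\Bir{\mathsf{Bir}}\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}\def\SO{\mathsf{SO}}\def\SU{\mathsf{SU}}\def\Sp{\mathsf{Sp}}
\def\aa{\mathfrak{a}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}\def\cV{\mathcal{V}}\def\cD{\mathcal{D}}\def\cQ{\mathcal{Q}}
\def\nd{\operatorname{nd}}\def\Sym{\operatorname{Sym}}\def\ch{\operatorname{ch}}
\def\vol{\operatorname{vol}}\def\tr{\operatorname{tr}}\def\Ann{\operatorname{Ann}}
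\def\Bp{\mathbf{B}_+}\def\tU{\widetilde U}

\begin{document}

\title[Zimmer program without lattices]{Calabi--Yau varieties, Kummer examples, and Zimmer program without lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary groups of automorphisms of a Calabi--Yau variety of any dimension. The variety is equivariantly birational to a finite quotient of a product $A\times Y$, where $A$ is abelian and the first dynamical degrees on $Y$ are computed in real hyperbolic spaces. Hence all Kazhdan groups, and all groups whose Zariski closure is semi-simple with no factor $\SO(1,m)$, virtually act through the abelian factor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Zimmer Program}
Zimmer proposed that actions of higher rank lattices on compact manifolds are assembled from algebraic examples. Lower bounds for the dimension of such actions are due to Cantat \cite{Ca} in the K\"ahler case, to Cantat and Xie \cite{CX} for birational actions, and to Brown, Fisher and Hurtado \cite{BFH} for smooth actions; see \cite{RHW} for recent work on analytic actions. Cantat and Zeghib \cite{CZ} obtained a classification. If a lattice in a simple group of rank $n-1\geq 2$ acts on a compact K\"ahler $n$-fold with infinite image in cohomology, the action comes from an affine action on a torus.

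This raises two questions. What happens when the dimension is large compared with the rank? Does the rigidity come from the lattice, or from complex geometry? We answer both for varieties with trivial canonical class. The conclusion holds in every dimension, for thin groups as well as lattices, and for all simple Lie groups except $\SO(1,m)$.

\subsection{Automorphisms}
A {\bf Calabi--Yau variety} is a normal complex projective variety $X$ with canonical singularities and $K_X\equiv 0$. A group $\Gamma\subset\Aut(X)$ acts on the real N\'eron--Severi space $N^1(X)$. We denote by $G$ the identity component, as a real Lie group, of the Zariski closure of its image.

There are two classical sources of large groups. Every subgroup of $\GL_k(\mathbf Z)$ acts on the $k$-th power of an elliptic curve. On the other hand, K3 surfaces and hyperk\"ahler manifolds carry non-elementary groups that do not come from tori. These preserve a Lorentzian form, so they act on a real hyperbolic space.

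\subsection{Rigidity and Kummer examples}

\begin{defi}
A {\bf Kummer decomposition} of $(X,\Gamma)$ consists of a finite index subgroup $\Gamma_0\subset\Gamma$ and a birational map $X\dashrightarrow (A\times Y)/F$, where
\begin{itemize}
\item $A$ is an abelian variety and $Y$ is a Calabi--Yau variety with $h^1(\mathcal O_Y)=0$;
\item $F$ is a finite group acting diagonally;
\item every $\gamma\in\Gamma_0$ lifts to a pair $(\gamma_A,\gamma_Y)\in\Aut(A)\times\Bir(Y)$.
\end{itemize}
When $Y$ is a point, $(X,\Gamma)$ is a (birational) {\bf Kummer example}.
\end{defi}

We write $d_1$ for the first dynamical degree and $\ell$ for the translation length of an isometry of real hyperbolic space.

\begin{main}
Let $X$ be a Calabi--Yau variety and $\Gamma$ any subgroup of $\Aut(X)$. There is a Kummer decomposition with the following properties.
\begin{enumerate}
\item There are finitely many morphisms $\rho_i\colon G\to\SO^0(1,m_i)$ and $\chi_i\colon G\to\R$, each trivial or onto, and constants $c_i\geq0$, such that
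\[
\log d_1(\gamma_Y)=\max_i\big(c_i\,\ell(\rho_i(\gamma))+\chi_i(\gamma)\big)\qquad(\gamma\in\Gamma_0).
\]
In particular, $d_1(\gamma_Y)=1$ if $G$ has no quotient $\SO^0(1,m)$ with $m\geq1$.
\item If $\Gamma$ has property $(T)$, or if $G$ is reductive with no such quotient, one can take $\gamma_Y=\mathrm{id}_Y$ for all $\gamma\in\Gamma_0$.
\end{enumerate}
\end{main}

Assertion (2) covers lattices in higher rank simple groups, in $\Sp(m,1)$ for $m\geq2$, and in $\mathsf F_4^{-20}$. It also covers groups for which superrigidity fails, such as free groups with $G=\SL_3(\R)$ or $G=\mathsf{PU}(2,1)$.

\begin{cor}\label{cor:dim}
In case (2), every non-compact simple factor of $G$ has a non-trivial complex Lie algebra representation of dimension at most $\dim X$. If moreover $\Gamma$ has a Zariski dense orbit, then $(X,\Gamma)$ is a Kummer example.
\end{cor}

The assumption on $K_X$ is a real restriction of our method: unlike \cite{CZ}, we do not treat all uniruled or non-minimal varieties. One obstacle is that flips may destroy the regularity of an action \cite{Le}. For polarized actions on manifolds, however, minimality is automatic.

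\begin{thm}\label{thm:smooth}
Let $X$ be any smooth projective variety. Suppose that $\Gamma\subset\Aut(X)$ acts strongly irreducibly on a subspace $V\subset N^1(X)$ of dimension $\geq2$ containing an ample class, and that its Zariski closure in $\GL(V)$ is not locally isomorphic to any $\SO(1,m)$. Then $K_X$ is nef. If $K_X\equiv0$, then $X$ is an \'etale quotient of an abelian variety.
\end{thm}

If $\Gamma$ also has a Zariski dense orbit, then $K_X\equiv0$ follows from abundance, a proof of which is announced in \cite{HJL}. We do not use abundance.

\subsection{Strategy of the proof}
Cantat and Zeghib find a $G$-invariant cone inside the nef cone. This fails for thin groups. We use instead a larger cone, defined by the Hodge--Riemann relations, which is convex by a theorem of Kashiwara and Kawai. In \S\ref{sec:hodge} we show that, unless $\SO(1,m)$ is involved, a highest weight class of numerical dimension $\nu$ has three translates with $\beta_1^\nu\beta_2^\nu\beta_3^\nu\neq0$. This holds on every compact K\"ahler manifold. In higher rank we follow Dinh and Sibony \cite{DS}. In rank one we use the Hodge--Riemann relations in higher degrees.

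In \S\ref{sec:generic} a random walk provides such triples which are nef and generic. Sections \ref{sec:c2} and \ref{sec:flat} show that they come from the abelian factor of the Beauville--Bogomolov decomposition, once some divisors are contracted. Indeed, the second Chern class of any other factor would be killed by each $\beta_i^\nu$, and every monomial of degree $3\nu-2$ in the $\beta_i$ is divisible by one of these powers. The Main Theorem is proved in \S\ref{sec:proof}, and Theorem \ref{thm:smooth} in \S\ref{sec:smooth}.

\section{Hodge theory and independent classes}\label{sec:hodge}

\subsection{Lefschetz modules}
Let $M=\bigoplus_{k=0}^nM^k$ be a finite dimensional real vector space, with a non-degenerate symmetric form pairing $M^k$ with $M^{n-k}$. Let a vector space act on $M$ by commuting self-adjoint operators of degree one. Such an operator $u$ {\bf polarizes} $M$ if, for $2k\leq n$, the map $u^{n-2k}\colon M^k\to M^{n-k}$ is bijective and $(-1)^k(x,u^{n-2k}x)>0$ for all non-zero $x\in M^k$ with $u^{n-2k+1}x=0$. These $x$ are called primitive.

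Fix a connected component $\cL$ of the set of polarizing elements. We call $M$ a {\bf Lefschetz module} of degree $n$, and the elements of $\overline\cL$ {\bf L-nef}. We use two known theorems.
\begin{itemize}
\item[(C)] The cone $\cL$ is convex \cite[Proposition 1.2.2]{KK}.
\item[(D)] If $b$ is L-nef, then $M/\ker b$, with the form $(x,by)$, is a Lefschetz module of degree $n-1$ polarized by $\cL$. This is the descent lemma \cite[Lemma 1.16]{CKS}, \cite[Theorem 3.2]{Cat}.
\end{itemize}

\begin{lem}\label{lem:prim}
If $b$ is L-nef, then $\cL$ polarizes $\ker b/(\ker b\cap bM)$.
\end{lem}

\begin{proof}
The induced form is non-degenerate because $(\ker b)^\perp=bM$. Let $u\in\cL$ and $m=n-2k\geq0$. Let $x\in M^k\cap\ker b$ satisfy $x\notin bM$ and $u^{m+1}x\in bM$. By (D), $u^{m+1}x=u^{m+1}bz$ for some $z\in M^{k-1}$. Then $x-bz$ is primitive and non-zero. Since $b^2u^{m+1}z=0$, the class $z$ is primitive or zero after two descents. Thus
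\[
(-1)^k(x,u^mx)=(-1)^k(x-bz,u^m(x-bz))+(-1)^{k-1}(z,b^2u^mz)>0.
\]
This also shows that $u^m$ is injective, hence bijective, in degree $k$.
\end{proof}

\subsection{Lefschetz algebras}\label{par:alg}
A {\bf Lefschetz algebra} is a graded commutative algebra $M$ with $M^0=\R$ which is a Lefschetz module for the action of $M^1$ and a form $\int xy$. The basic example is $\bigoplus H^{k,k}(X,\R)$, with $\cL$ containing the K\"ahler cone. Every connected group of automorphisms of $M$ preserves $\cL$.

For $b$ L-nef, put $\nd(b)=\max\{k: b^k\neq0\}$. Fix $u\in\cL$. Descent has the following consequences.
\begin{itemize}
\item[(a)] If $\Theta\neq0$ is a product of $k$ L-nef classes, then $M/\Ann\Theta$ is a Lefschetz algebra and $\int\Theta u^{n-k}>0$. If $k=n-2$, the form $\int\Theta xy$ on $M^1$ has exactly one positive eigenvalue.
\item[(b)] For L-nef classes $b_i$, the function $I\mapsto\nd(\sum_{i\in I}b_i)$ is submodular. Indeed, by (a) the polynomial $\int(t_0u+\sum t_ib_i)^n$ is Lorentzian, so its support is M-convex \cite{BH}.
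\item[(c)] If $x\neq0$ and $b$ are L-nef, then $xb^j\neq0$ for $j<\nd(b)$. Otherwise take $j$ minimal with $xb^j=0$, and $\Theta=b^{j-1}u^{n-j-1}$. Then $x$ has non-negative square and is orthogonal to $b$, which has positive square. So $x$ is in the kernel of the form, contradicting minimality.
\end{itemize}

\begin{lem}\label{lem:norm}
Let $H$ be L-nef with $H^n\neq0$. There is a constant $c$ such that $\Vert g|_{M^1}\Vert\leq c\Vert gH\Vert$ for all automorphisms $g$ preserving $\cL$ and $\int$.
\end{lem}

\begin{proof}
A form $q$ as in (a) satisfies $q(x,y)q(z,z)\leq2q(x,z)q(y,z)$ on L-nef classes. Apply this to $(x,y,z)=(u,H',H)$, with $H'=g^{-1}H$. The ratio $\int uH^{n-1-j}H'^j/\int H^{n-j}H'^j$ at most doubles when $j$ increases by one. Hence $\int(gu)H^{n-1}\leq c\int(gH)H^{n-1}$. By (c), the left side is comparable to $\Vert gu\Vert$, which controls $\Vert g|_{M^1}\Vert$.
\end{proof}

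\subsection{Three independent translates}
Let $G$ be the identity component of a real algebraic group. Let $\aa$ be the Lie algebra of a maximal split torus in a reductive Levi subgroup. A weight $\lambda\in\aa^\vee$ is {\bf hyperbolic} if it is non-trivial on at most one simple factor, and this factor, if any, is locally isomorphic to some $\SO(1,m)$.

\begin{thm}\label{thm:three}
Let $G$ act algebraically on a Lefschetz algebra $M$, preserving $\int$. Let $N\subset M^1$ be an invariant subspace containing an L-nef class $H$ with $H^n\neq0$. Let $\lambda$ be a vertex of the weight polytope of $N$, and let $\beta\neq0$ be L-nef of weight $\lambda$, with $\nu=\nd(\beta)$. If $\lambda$ is not hyperbolic, there are $g_1,g_2,g_3\in G$ such that
\[
(g_1\beta)^\nu(g_2\beta)^\nu(g_3\beta)^\nu\neq0.
\]
\end{thm}

The case of rank one rests on the next lemma.

\begin{lem}\label{lem:xx}
Let $T=\exp(\aa)\times C$ act on a Lefschetz algebra $M$, with $C$ a compact torus. Let $\theta\in\mathrm{Lie}(T)_\C$ act with real eigenvalues. Suppose that they are $\leq k\rho$ on $M^k_\C$ for every $k$, and $<\rho$ on the $C$-invariant part of $M^1$. If $x\in M^k_\C$ is non-zero and $\theta x=k\rho x$, then $x\bar x\neq0$.
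\end{lem}

\begin{proof}
By (C), there is a $C$-invariant class $u\in\cL$. Write $u=u_1+\dots+u_r$ as a sum of $\aa$-eigenvectors, ordered by decreasing eigenvalue for a generic element of $\aa$. Flowing by this element shows that $u_1$ is L-nef.

Let $m_1$ be maximal with $u_1^{m_1}x\neq0$, and descend $m_1$ times along $u_1$. In the resulting module $x$ is non-zero and killed by $u_1$. It is not in the image of $u_1$, where the eigenvalues of $\theta$ in degree $k$ are $<k\rho$. So $x$ survives in the module given by Lemma \ref{lem:prim}.

This module is polarized by $u_2+\dots+u_r$. The group $T$ acts on it, preserving the form up to a positive character, and the bounds on $\theta$ persist. We repeat with $u_2,\dots,u_r$. The last module is polarized by $0$, so its form is definite. Thus $\int x\bar x\prod u_j^{m_j}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Suppose first that the Weyl orbit of $\lambda$ has at least three elements. Then $\beta$ has three translates $\beta_i$ with distinct weights. Let $\Theta$ be a monomial in the $\beta_i$ with $\Theta\beta_i\neq0$ and $\Theta\beta_j\neq0$, where $i\neq j$. If $\Theta\beta_i\beta_j=0$, then $\beta_i$ and $\beta_j$ are proportional in $M/\Ann\Theta$ by (a), although their weights differ. So $\Theta\beta_i\beta_j\neq0$. Induction on the degree gives $\beta_1^\nu\beta_2^\nu\beta_3^\nu\neq0$.

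Otherwise $\lambda$ is non-trivial on exactly one simple factor, which has rank one and is not real hyperbolic. Its Lie algebra contains a copy of $\mathfrak{su}(2,1)$ with the same split torus \cite[Chapter IX, Theorem 3.1]{He}. So $\SL_3(\C)$ acts on $M_\C$. In a suitable basis, the split torus is generated by $h=\mathrm{diag}(1,0,-1)$, with $\lambda(h)>0$, and $\mathrm{diag}(i,-2i,i)$ generates a circle $C\subset\SU(2,1)$.

By Lemma \ref{lem:norm}, $N$ and $M^1$ have the same weight polytope. Choose $a\in\aa$ at which $\lambda$ is the only maximal weight of $M^1$, and put $\rho=\lambda(a)$. Then $a=th+a'$, where $t>0$ and $a'$ commutes with $\SL_3(\C)$. The eigenvalues of $a$ on $M^k$ are at most $k\rho$. If not, take an eigenvector $x$ that maximizes the ratio of eigenvalue to degree, and has maximal degree among those. Lemma \ref{lem:xx}, with this ratio in place of $\rho$, gives $x^2\neq0$, a contradiction.

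Let $b$ be the $\lambda$-component of a $C$-invariant element of $\cL$. Both $b$ and $cb-\beta$, for $c$ large, are L-nef. Put $k=\nd(b)$. Then $b^k$ is a highest weight vector for $\SL_3(\C)$, and its weight is a positive multiple of the root $\epsilon_1-\epsilon_3$. Let $y_{ij}$ be its Weyl translate corresponding to $\epsilon_i-\epsilon_j$. Up to scalars, $\overline{y_{12}}=y_{23}$, and $y_{31}$ is the $k$-th power of a real translate of $b$.

The element $\theta=t\,\mathrm{diag}(1,-1,0)+a'$ is conjugate to $a$, and $\theta y_{12}=k\rho y_{12}$. On $C$-invariant classes it acts as $\frac34a+\frac14(-th+a')$. Its eigenvalues on the $C$-invariant part of $M^1$ are therefore $<\rho$. Lemma \ref{lem:xx} gives $y_{12}y_{23}\neq0$. Permuting the indices cyclically, $y_{31}y_{12}\neq0$. We can now apply Lemma \ref{lem:xx} in $M/\Ann(y_{31})$, and get
\[
y_{12}\,y_{23}\,y_{31}\neq0.
\]
By Zariski density there are $g_i\in G$ with $\nd(\sum g_ib)=3k$. By (b), replacing one $g_ib$ by $g_i\beta$ lowers this number by at most $k-\nu$. So $\nd(\sum g_i\beta)\geq3\nu$, as required.
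\end{proof}

\section{Invariant cones and generic nef classes}\label{sec:generic}

\subsection{Leading weights}
In this section $X$ is any projective variety. We pass freely to finite index subgroups of $\Gamma$, and assume that $\Gamma$ maps into $G$. Divisor classes and their pull-backs have the same name.

Let $\varphi\colon X\dashrightarrow S$ be a dominant equivariant map with irreducible general fiber, where $\Gamma$ acts on the projective variety $S$ by automorphisms. Let $X_s$ be the closure of a very general fiber, of dimension $n\geq1$. Fix an invariant subspace of $N^1(X)$ containing an ample class; except in \S\ref{sec:smooth}, it is all of $N^1(X)$. Let $N$ be its image in $N^1(X_s)$ and $\cN\subset N$ the cone of nef classes. The group $G$ acts on $N$ and preserves its intersection form, while $\Gamma$ preserves $\cN$.

Let $a(\gamma)\in\aa^+$ be the Jordan projection of $\gamma$ in the reductive quotient of $G$. A weight $\lambda$ of $N$ is {\bf leading} if it is the only maximal weight at $a(f)$, for some loxodromic $f\in\Gamma$. The closed cone spanned by the $a(\gamma)$ is convex with non-empty interior, and the rays of loxodromic elements are dense in it \cite{Be,BQ}. Hence
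\begin{equation}\label{eq:radius}
\log(\text{spectral radius of $\gamma$ on $N$})=\max_{\lambda\text{ leading}}\lambda(a(\gamma)).
\end{equation}

\begin{lem}\label{lem:generic}
Let $\lambda$ be a leading weight. There are a $G$-invariant irreducible algebraic cone $\cV\subset N_\C$, and a probability measure on $\P(\cV\cap\cN\cap G N_\lambda)$ which gives no mass to proper subvarieties of $\P(\cV)$.
\end{lem}

\begin{proof}
Let $f$ be as in the definition. Choose finitely many $\gamma_i\in\Gamma$ that generate a Zariski dense subgroup, and send the attracting flag of $f$ to flags transverse to its repelling flag. Let $\mu$ be the uniform measure on $f^m$ and the $f^m\gamma_if^m$. For $m$ large, the Cartan projections of long products of these elements lie in a narrow cone around $a(f)$ \cite{Be}. So $\lambda$ is the only maximal weight at the Lyapunov vector $a_\mu$.

For almost every two-sided sequence $\omega$, consider the endomorphism of $N^1(X)$ that multiplies each Oseledets subspace by its exponent. It preserves every $G$-invariant line in the tensor algebra. By Chevalley's theorem it lies in $\mathrm{Lie}(G)$, where it is conjugate to $a_\mu$. The top Oseledets subspace $E(\omega)\subset N$ is therefore a translate of $N_\lambda$. It depends only on the past of $\omega$. It contains a non-zero nef class, obtained by pushing an ample class from the remote past.

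Consider the probability measures on pairs $(\text{past of }\omega,[x])$, with $x\in E(\omega)\cap\cN$, whose first marginal is the Bernoulli measure. They form a compact convex set preserved by the Markov operator. A fixed point gives a $\mu$-stationary measure on $\P(\cN\cap GN_\lambda)$.

We conclude by Furstenberg's argument. Among irreducible subvarieties of positive mass, take those of least dimension, and among these those of greatest mass. They are finite in number, and stationarity shows that the support of $\mu$ permutes them. So each is $G$-invariant. Restrict the measure to one of them.
\end{proof}

Fix $\lambda$, and draw $\beta_1,\beta_2,\beta_3$ independently from this measure. Almost surely the triple is {\bf generic}: an intersection number of a monomial in the $\beta_i$ with an algebraic cycle vanishes only if it vanishes on all of $\cV^3$. Indeed, there are only countably many such equations. Put
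\[
\alpha=\beta_1+\beta_2+\beta_3,\qquad\nu=\nd(\beta_i).
\]

\subsection{Invariant subvarieties and movable classes}
{\it Assume now that $\lambda$ is not hyperbolic.}

\begin{pro}\label{pro:sub}
Let $Z$ be a subvariety of the graph of $\varphi$ that dominates $S$ and has finite $\Gamma$-orbit. Then $\nd(\alpha|_{Z_s})=3\nd(\beta_1|_{Z_s})$. In particular $\nd(\alpha)=3\nu$.
\end{pro}

\begin{proof}
We may assume that $Z$ is invariant. Replace it by an equivariant resolution, and put $M=\bigoplus H^{k,k}(Z,\R)/\Ann[Z_s]$. Since $[Z_s]$ is proportional to a power of a nef class, $M$ is a Lefschetz algebra. By Deligne's theorem on invariant cycles it embeds in $H^*(Z_s,\R)$. So classes that are ample on $Z_s$ satisfy hard Lefschetz on $M$, and the elements of $\cN$ are L-nef.

The Zariski closure of $\Gamma$ in $\GL(N^1(X)\oplus M)$ maps onto that in $\GL(N^1(X))$. If $\beta_1\neq0$ in $M$, apply Theorem \ref{thm:three} to its identity component and the image of $N$. Genericity concludes.
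\end{proof}

A class is {\bf movable} if it is a limit of positive multiples of classes of linear systems without fixed part.

\begin{lem}\label{lem:mov}
Let $W$ be a normal projective variety, generically finite over $X_s$, and $P$ a movable class on $W$. Then $P=0$ in each of these cases:
\begin{enumerate}
\item $P\alpha^{3\nu-1}H^{n-3\nu}=0$ for an ample class $H\in N$;
\item $P\beta^\nu H^{n-\nu-1}=0$ for all $\beta\in\cV$ and all $H\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $P$ and $P^2$ are non-negative on products of nef classes. If $P\neq0$, the argument of \S\ref{par:alg}(c) gives first $PH^{n-1}>0$, and then
\begin{equation}\label{eq:mov}
Pb^jH^{n-1-j}>0\qquad\text{for $b$ nef and $j<\nd(b)$}.
\end{equation}
This settles (1).

For (2), let $\beta\in\cV$ be nef with $\nd(\beta)=\nu$, and let $H\in N$ be ample. For the form $q(x,y)=xy\beta^{\nu-1}H^{n-\nu-1}$ we have $q(\beta,\beta)=q(P,\beta)=0$, $q(P,P)\geq0$ and $q(\beta,H)>0$. By the Hodge index theorem, $P-c\beta\in\ker q$, where
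\[
P\beta^{\nu-1}H^{n-\nu}=c\,\beta^\nu H^{n-\nu}.
\]
Differentiating in $H$ shows that $c=c(\beta)$ does not depend on $H$. By Zariski density, this identity of polynomials in $H$ defines a regular function $c$, homogeneous of degree $-1$, on the part of $\cV$ where the polynomial $\beta^\nu H^{n-\nu}$ is non-zero. This part contains the $G_\C$-orbit of $\beta_1$.

Now $\beta_1$ is a highest weight vector of positive weight for some $\SL_2(\C)\to G_\C$. So $c$ pulls back to a regular function of negative degree on $\C^2\setminus\{0\}$. It must vanish, and \eqref{eq:mov} gives $P=0$.
\end{proof}

\section{Nef classes and the second Chern class}\label{sec:c2}

\subsection{Statement}
No group acts in this section or the next. Let $X$ be a normal projective $n$-fold, smooth in codimension two, and let $H$ be twice a very ample class. Let $\beta_1,\beta_2,\beta_3$ be nef classes of numerical dimension $\nu\geq1$, whose sum $\alpha$ has numerical dimension $d=3\nu$.

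Let $B$ be a reduced divisor, and $\tU$ a connected finite \'etale cover of $U=X_{\rm reg}\setminus B$. Suppose that $\tU$ is isomorphic in codimension one to
\[
\Pi=A\times Y_1\times\dots\times Y_p,
\]
where $A$ is abelian and each $Y_j$ is a $\Q$-factorial irreducible Calabi--Yau or irreducible symplectic variety, in the sense of \cite{GGK,HP}. Let $W$ denote any smooth projective compactification of $\tU$ with a morphism to $X$. We call $W\setminus\tU$ the {\bf boundary}, and assume:
\begin{itemize}
\item[(H1)] each $\beta_i$ has numerical dimension $<\nu$ on each component of $B$;
\item[(H2)] if a pseudo-effective integral divisor on $W$ has degree zero on one of the four curve classes $\beta_i^\nu H^{n-\nu-1}$, $\alpha^{d-1}H^{n-d}$, then it is numerically equivalent to an $\R$-divisor supported on the boundary.
\end{itemize}
Classes on $W$ push forward to $N^1(\Pi)=N^1(A)\oplus\bigoplus N^1(Y_j)$.

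\begin{thm}\label{thm:flat}
For each $j$, one of the $\beta_i$ has zero component in $N^1(Y_j)$.
\end{thm}

We argue by contradiction, and fix a factor $Y=Y_j$, of dimension $r\geq2$, on which all three components are non-zero. They are movable classes. We use the following facts from \cite{GGK}.
\begin{itemize}
\item The holonomy group of $Y$ is $\SU(r)$ or $\Sp(r/2)$, and it preserves every saturated subsheaf of degree $\geq0$ of a tensor sheaf. In particular all reflexive symmetric powers of $\Omega_Y$ are stable.
\item Every linear representation of $\pi_1(Y_{\rm reg})$ has finite image.
\end{itemize}

The sheaf $\Omega_Y$ defines a direct summand of $\Omega_{\tU}$. Choose $W$ so that it extends to a vector bundle $\cE$. Then $c_1(\cE)$ is supported on the boundary. Let $\pi\colon\P(\cE)\to W$ be the bundle of rank one quotients and $\xi$ its tautological class. Fix an ample class $\eta_0$ on $W$ such that $\eta=\xi+\eta_0$ is ample.

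Let $\Sigma$ be the product of $\beta_i^\nu$ with $n-\nu-2$ nef classes from $X$. For every boundary divisor $E$,
\begin{equation}\label{eq:invisible}
E\cdot\Sigma\equiv0,\qquad\beta_i\cdot\Sigma\equiv0,\qquad c_1(\cE)\cdot\Sigma\equiv0.
\end{equation}
Indeed, the image in $X$ of a hyperplane section of $E$ lies in $B$, where (H1) applies, or has codimension at least three. In particular, the boundary has degree zero on the four curve classes of (H2).

\subsection{Stability}
Let $C$ be one of these four classes. For a cycle $Z$ of codimension $k\leq r$ in $\P(\cE)$, put $\deg Z=\xi^{r-k}\cdot Z\cdot C$. Call a subvariety {\bf dominant} if it maps onto $W$. Non-dominant subvarieties have non-negative degree, and $\deg\P(\cE)=0$.

\begin{lem}\label{lem:stable}
Every $\Sym^k\cE$ is $C$-stable, and every proper dominant subvariety of $\P(\cE)$ has positive degree.
\end{lem}

\begin{proof}
Let $D$ be a divisor on $W$ whose image in $N^1(\Pi)$ is pseudo-effective and non-zero. The pull-back of this image differs from $D$ by boundary divisors, so $D\cdot C>0$ by (H2).

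By Campana and P\u aun \cite{CP}, torsion-free quotients of tensor powers of $\Omega_\Pi$ have pseudo-effective determinant. So if $\cF$ is a subsheaf of a tensor bundle of $\cE$, then $-c_1(\cF)$ is pseudo-effective on $\Pi$. If $\cF\subset\Sym^k\cE$ has intermediate rank, this class is non-zero, as one sees on a general slice $Y$. This proves stability.

Let $Z$ be dominant, of codimension $k\geq1$ and degree $e$ on the general fiber. Put $D=\pi_*(\xi^{r-k}Z)$. The fiberwise Chow form of $Z$ is a non-zero map
\[
\mathcal O(-D)\to(\Sym^e\cE^\vee)^{\otimes(r-k)}.
\]
So $D$ is pseudo-effective on $\Pi$. If it were zero there, the holonomy of $Y$ would preserve the Chow form of a general fiber of $Z$ up to scale. This is impossible, since the holonomy is transitive on $\P^{r-1}$.
\end{proof}

\subsection{Symmetric differentials}
Fix $\beta=\beta_i$ and $C=\beta^\nu H^{n-\nu-1}$. For $\delta>0$, let $\cD_\delta$ be the set of big classes of the form
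\[
\xi+\delta\eta+s\beta+E,\qquad s\geq0,\quad E\text{ an effective boundary divisor}.
\]

\begin{lem}\label{lem:big}
The set $\cD_\delta$ is not empty.
\end{lem}

\begin{proof}
Let $L$ be a rational class in the interior of the movable cone of $Y$. It is ample on a small modification $Y'$ \cite{BCHM}. By the theorems of Miyaoka and Mehta--Ramanathan, some very ample multiple $L'=qL$ cuts out a smooth complete intersection curve in $Y'_{\rm reg}$ on which $\Omega$ is semistable of degree zero. Filtering sections by their order along this curve gives
\[
h^0(Y'_{\rm reg},\Sym^j\Omega\otimes 2kL')\leq\binom{j+r-1}{r-1}\binom{2k+r-1}{r-1}(2kL'^r+1).
\]
Now filter the sections of $kL'\boxtimes kL'$ on $Y'\times Y'$ by their order along the diagonal. The $j$-th graded piece embeds in the space above, and the total dimension is asymptotic to $(k^rL'^r/r!)^2$. So for large $k$ there is a non-zero piece with $j\geq c\,kq\vol(L)^{1/r}$, where $c>0$ depends only on $r$. Thus $\xi+\varepsilon L$ is pseudo-effective modulo the boundary, with $\varepsilon=2c^{-1}\vol(L)^{-1/r}$.

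Let $b\neq0$ be the component of $\beta$ on $Y$, and $H_Y$ an ample class. Take $L$ between $tb+2H_Y$ and $tb+3H_Y$. Since $b$ is movable, $\vol(L)\geq(tb+H_Y)H_Y^{r-1}$, so $\varepsilon\to0$ as $t\to\infty$. Modulo the boundary, $L$ is bounded above by $t\beta$ plus a fixed multiple of $H$. The lemma follows.
\end{proof}

\subsection{Base loci}
The next two arguments adapt the method of H\"oring and Peternell \cite{HP} to the degenerate polarization $C$. We write $\Bp$ for the augmented base locus.

\begin{lem}\label{lem:base}
For each $\delta>0$ there is $D\in\cD_\delta$ such that $\Bp(D)$ has no dominant component.
\end{lem}

\begin{proof}
Over $\tU$, the set $\Bp(D)$ decreases when $s$ and $E$ increase. It therefore takes a minimal value $\mathbf B_\delta$, and $\mathbf B_\delta$ increases when $\delta$ decreases. Suppose that some $\mathbf B_{\delta_0}$ has a dominant component $Z$. Choose $\delta_0$ and $Z$ so that the codimension $k$ of $Z$ is minimal.

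By uniform global generation of multiplier ideals (see \cite[\S2]{ELMNP}), there is $c>0$ such that $Z\not\subset\Bp(\Delta+\frac{\delta_0}2\eta)$ for every effective $\R$-divisor $\Delta$ of multiplicity $<c$ along $Z$. So for $\delta\leq\delta_0/2$, every effective $\R$-divisor with class in $\cD_\delta$ has multiplicity $\geq c$ along $Z$.

Let $D\in\cD_\delta$ realize $\mathbf B_\delta$. Put $Z_0=\P(\cE)$. For $j\leq k$, no component of the dominant cycle $Z_{j-1}$ lies in $\Bp(D)$. Choose an effective $\Delta_j\equiv D$ containing none of them, and let $Z_j$ be the dominant part of $\Delta_j\cdot Z_{j-1}$. The cycle $Z_j$ has degree $(1+\delta)^j$ on the general fiber. By \eqref{eq:invisible},
\[
\deg Z_j\leq(1+\delta)\deg Z_{j-1}+\delta(1+\delta)^{j-1}\eta_0\cdot C.
\]
Hence $\deg Z_k=O(\delta)$. But $Z_k\geq c^kZ$, and $\deg Z>0$ by Lemma \ref{lem:stable}. This is a contradiction for small $\delta$.
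\end{proof}

\begin{pro}\label{pro:c2}
For every $\Sigma$ as in \eqref{eq:invisible}, we have $\ch_2(\cE)\cdot\Sigma\geq0$.
\end{pro}

\begin{proof}
Take $D$ as in Lemma \ref{lem:base}. On a modification of $\P(\cE)$ we have $D=Q+R$, with $Q$ nef and $R$ effective without dominant component. By \eqref{eq:invisible}, in any product containing $\Sigma$ we may replace $D$ by $D_0=\xi+\delta\eta$.

The class $D_1=D_0+\eta_0=(1+\delta)\eta$ is nef, and $\eta_0^2R\Sigma\equiv0$ for dimension reasons. Hence
\[
D_0^iR\Sigma\equiv(D_1^i-i\eta_0D_1^{i-1})R\Sigma,\qquad\eta_0D_1^{i-1}R\Sigma\equiv\eta_0D_0^{i-1}R\Sigma.
\]
It follows that
\begin{align*}
D_0^{r+1}\Sigma&=Q^{r+1}\Sigma+\sum_{i=0}^rD_0^iQ^{r-i}R\Sigma
\geq-r\sum_{i=1}^r\eta_0D_0^{i-1}Q^{r-i}R\Sigma\\
&=-r\,\eta_0(D_0^r-Q^r)\Sigma\geq-r\,\eta_0D_0^r\Sigma.
\end{align*}
Let $\delta\to0$. The right side tends to $-r\eta_0c_1(\cE)\Sigma=0$. The left side tends to $(c_1(\cE)^2-c_2(\cE))\Sigma=\ch_2(\cE)\Sigma$.
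\end{proof}

\section{Flat bundles}\label{sec:flat}

We finish the proof of Theorem \ref{thm:flat}. Every monomial of degree $\geq d-2$ in the $\beta_i$ is divisible by some $\beta_i^\nu$. So for $\cF=\Sym^k\cE$, and $\Theta=\alpha^jH^{n-2-j}$ with $d-2\leq j\leq n-2$,
\begin{equation}\label{eq:BG}
c_1(\cF)\cdot\Theta\equiv0,\qquad\ch_2(\cF)\cdot\Theta\geq0.
\end{equation}
Let $W_j\subset W$ be the preimage of a very general intersection of $j$ members of $|H|$, and put $Z=W_{n-d}$. The class $\alpha$ is nef and big on $Z$.

\subsection{Restriction}
The first step is Bogomolov's restriction argument (compare \cite{La}).

\begin{lem}\label{lem:restrict}
Every $\Sym^k\cE|_Z$ is $\alpha^{d-1}$-stable of degree zero.
\end{lem}

\begin{proof}
Put $\Theta=\alpha^{d-1}H^{n-d-j-1}$. By Lemma \ref{lem:stable} and induction, assume that $\cF$ is $\Theta H$-stable on $W_j$. Suppose that its restriction to $W_{j+1}$ has a torsion-free quotient $\cQ$ of intermediate rank $e$ with $c_1(\cQ)\Theta\leq0$. The kernel $\cF'$ of $\cF\to\cQ$ satisfies $2\ch_2(\cF')\Theta\geq eH^2\Theta$ on $W_j$, by \eqref{eq:BG}.

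Let $r_i$ be the ranks and $\mu_iH^2\Theta$ the slopes of the Harder--Narasimhan factors of $\cF'$. Since $\cF(-H)\subset\cF'\subset\cF$, we have $\mu_i\in[-1,0]$, and $\sum r_i|\mu_i|=e$. Bogomolov's inequality and the Hodge index theorem give
\[
2\ch_2(\cF')\Theta\leq\sum r_i\mu_i^2\,H^2\Theta.
\]
(For real nef classes this follows by approximation from the ample side, under which the slopes converge.) So each $\mu_i$ is $0$ or $-1$. The factor of slope zero is a subsheaf of $\cF$ of corank $e$, contradicting stability.
\end{proof}

\subsection{The null locus}
By \cite{CT}, $\Bp(\alpha|_Z)$ is the union of the {\bf null} subvarieties, those of positive dimension on which the top power of $\alpha$ vanishes.

\begin{lem}\label{lem:null}
The set $\Bp(\alpha|_Z)\cap\tU$ has codimension at least two in $Z$.
\end{lem}

\begin{proof}
Otherwise, a very general $d$-dimensional linear section of $X$ contains a null divisor that meets $U$. Each section has finitely many null divisors. They sweep out an irreducible divisor $\mathbf D$ in the incidence variety
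\[
\{(x,h_1,\dots,h_{n-d})\in X\times|H|^{n-d}\ :\ x\in h_1\cap\dots\cap h_{n-d}\}.
\]
If $\mathbf D$ does not dominate $X$, it is the preimage of a prime divisor $D\not\subset B$ with $D\alpha^{d-1}H^{n-d}=0$. This contradicts (H2), because $D$ gives a non-zero effective divisor on $\Pi$.

So $\mathbf D$ dominates $X$, and has positive degree in one of the variables $h_i$ over a general point. Fix the other variables very generally. They cut out a $(d+1)$-fold $X_1$. For general $x\in X_1$ we get a hypersurface $\Delta_x$ of the hyperplane $x^\perp\subset|H|$. Its linear span is either $x^\perp$, or the orthogonal of a line through $x$. Since $X$ contains no line, $x\mapsto\Delta_x$ is generically finite.

The Chow forms of the $\Delta_x$ therefore define a big linear system on $X_1$. For a general pencil $l\subset|H|$, the member $D_l$ of this system is supported on the closure of $\{x:\Delta_x\cap l\neq\emptyset\}$. Each of its components is covered by null $(d-1)$-folds, so $\alpha^dD_l=0$. This is absurd, because $D_l$ is big and $\alpha^dH>0$ on $X_1$.
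\end{proof}

\subsection{A flat limit}
Flatness for nef and big classes is studied in \cite{Ji}. We need only the following statement.

\begin{lem}\label{lem:limit}
On $Z\setminus\Bp(\alpha|_Z)$ there are a flat unitary bundle $\cE_\infty$ and a non-zero holomorphic map $\Phi\colon\cE\to\cE_\infty$ whose norm has at most polynomial growth along $\Bp(\alpha|_Z)$.
\end{lem}

\begin{proof}
Write $\Bp=\Bp(\alpha|_Z)$. Choose a smooth form $\alpha_0\in\alpha$, a K\"ahler form $\omega$, and $\psi\leq0$ with analytic singularities exactly along $\Bp$, such that $\alpha_0+dd^c\psi\geq\omega$. Let $g$ be a sum of squared norms of sections of a line bundle that cut out $\Bp$. By Yau's theorem there are K\"ahler forms
\[
\omega_t=\alpha_0+t\omega+dd^c\phi_t,\qquad\omega_t^d=c_t(g+t)\omega^d,\qquad\sup\phi_t=0,
\]
where $c_t$ tends to a positive limit as $t\to0$. By the estimates of \cite[\S\S4--5]{BEGZ}, along a subsequence $\phi_t$ converges smoothly off $\Bp$, and the limit of $\omega_t$ is K\"ahler there.

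The Harder--Narasimhan slopes of $\cE$ for $\omega_t$ tend to zero, by Lemma \ref{lem:restrict}. Along the Hermitian--Yang--Mills flow, the $L^2$ norm of the mean curvature converges to the value given by these slopes \cite{Si}, and its pointwise norm is a subsolution of the heat equation. So there are metrics $h_t$ on $\cE$ whose mean curvature for $\omega_t$ tends to zero uniformly. By \eqref{eq:BG} and the Chern--Weil formula, their full curvature tends to zero in $L^2$. By Uhlenbeck compactness \cite{UY}, a subsequence converges off $\Bp$, up to gauge and without bubbling, to a flat unitary bundle $\cE_\infty$.

Let $\Phi_t$ be the identity from $\cE$, with a fixed metric, to $(\cE,h_t)$. Then $\Delta_{\omega_t}\log|\Phi_t|^2\geq-c\tr_{\omega_t}\omega-1$ for a constant $c$ and small $t$. The function $v_t=\log|\Phi_t|^2+(c+1)(\psi-\phi_t)$ satisfies
\[
\Delta_{\omega_t}v_t\geq\tr_{\omega_t}\omega-(c+1)d-1.
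\]
At a maximum of $v_t$ the trace is bounded, so $g+t$ is bounded below. The maxima therefore stay in a compact subset of $Z\setminus\Bp$. Rescale $h_t$ so that $\max v_t=0$. Then $|\Phi_t|^2\leq e^{-(c+1)\psi}$, and $|\Phi_t|$ is bounded below at the maxima. A limit of the $\Phi_t$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Put $Z^\circ=(Z\cap\tU)\setminus\Bp(\alpha|_Z)$. Lemma \ref{lem:null} and the Lefschetz theorem for quasi-projective manifolds \cite{GM} give
\[
\pi_1(Z^\circ)=\pi_1(\tU)=\pi_1(A)\times\prod\pi_1(Y_{j,\rm reg}).
\]
So $\cE_\infty|_{Z^\circ}$ has virtually abelian monodromy, and its symmetric powers are sums of flat unitary bundles of bounded rank. For large $k$, the map $\Sym^k\Phi$ gives a non-zero map from $\Sym^k\cE$ to a flat unitary bundle of smaller rank.

Blow up so that $Z\setminus Z^\circ$ is a normal crossing divisor. All its components have degree zero on $\alpha^{d-1}$, by \eqref{eq:invisible} and \cite{CT}. Our map has polynomial growth, so it is meromorphic into Deligne's extension. Its image is a quotient $\cQ$ of $\Sym^k\cE$ of intermediate rank. The flat metric induces a semi-negative metric on $\det\cQ$, with at most logarithmic poles along $Z\setminus Z^\circ$. Hence $c_1(\cQ)\alpha^{d-1}\leq0$, contradicting Lemma \ref{lem:restrict}.
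\end{proof}

\section{Contractions and Kummer decompositions}\label{sec:proof}

\subsection{Exceptional divisors}
Let $X$ be a Calabi--Yau variety and $X'\to X$ a $\Q$-factorial terminalization. The group $\Gamma$ acts on $X'$ by isomorphisms in codimension one. A set of prime divisors is {\bf exceptional} if no non-zero effective combination of them is movable. Such a set is finite \cite{Bo}.

Let $B$ be the sum of an invariant exceptional set. A minimal model program contracts exactly $B$, and gives a $\Q$-factorial Calabi--Yau variety $X_B$ \cite{BCHM,Dr}. By the decomposition theorem \cite{GGK,HP}, there is a Galois cover $A\times Y\to X_B$, \'etale in codimension one, whose group $F$ acts diagonally. Here $A$ is abelian, and $Y$ has a further such cover which is a product of irreducible Calabi--Yau and symplectic varieties.

The fundamental group of $(X_B)_{\rm reg}$ is finitely generated, so a finite index subgroup of $\Gamma$ lifts to $A\times Y$. The lifts are diagonal, because $A$ is the Albanese variety and $\Bir(Y)$ is countable. We have obtained a Kummer decomposition.

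Let $A'\subset A$ be an abelian subvariety, stable under the linear parts of $F$ and of the lifts. It defines an equivariant map
\[
\varphi\colon X'\dashrightarrow S=(A/A')/F.
\]
Call $\varphi$ a {\bf Kummer fibration} if it is a morphism near its general fiber and no component of $B$ dominates $S$. The choice $B=0$, $A'=A$ gives one. {\it Fix a Kummer fibration with $\dim S$ maximal}, over all finite index subgroups. We may assume that $Y$ is not a point, and we use the notation of \S\ref{sec:generic}.

If $B_1\supset B$ is another invariant exceptional divisor, its cover $A_1\times Y_1$ can be chosen to dominate $A\times Y$. The map to $A/A'$ factors through $A_1$. So $\varphi$ is also defined by an invariant abelian subvariety $A_1'\subset A_1$. Taking components on a general fiber gives an equivariant linear map $N\to N^1(Y_1)$.

\begin{lem}\label{lem:enlarge}
Let $\lambda$ be a leading weight. Assume that $B_1=B$, or that $\lambda\neq0$ and $\nd(\beta_1|_D)<\nu$ for each component $D$ of $B_1\cap X'_s$. Then $\beta_1$ has non-zero image in $N^1(Y_1)$.
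\end{lem}

\begin{proof}
Suppose not. By genericity, all of $\cV$ maps to zero. Let $q$ be the birational contraction from $X'_s$ to the corresponding finite quotient of $A_1'\times Y_1$. For $v\in N$ we have $v=q^*q_*v+\sum n_D(v)D$, where $D$ runs over the components of $B_1\cap X'_s$. The linear forms $n_D$ are $G$-invariant, so they vanish on $GN_\lambda$ when $\lambda\neq0$. In both cases $v=q^*q_*v$ on $\cV$.

Let $v\in\cV$ be nef. Then $q_*v$ comes from a pseudo-effective, hence nef, class on $A_1'$. The negativity lemma, applied on both sides, shows that $v$ and $q_*v$ have the same pull-back to a resolution $T$ of $q$.

Let $A''$ be the largest abelian subvariety of $A_1'$ on which all these nef classes vanish. It is invariant, and $A''\neq A_1'$. A curve in $A'_1$ on which they all vanish lies in a translate of $A''$. So the fibers of $T\to X'_s$ are contracted by the map $\varphi_1$ to $(A_1/A'')/F_1$. Thus $\varphi_1$ is a morphism over a Zariski open subset of $S$.

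On $X'_s$ the class $\beta_1$ is pulled back by $\varphi_1$. It has numerical dimension $\nu$ on every divisor that dominates $\varphi_1(X'_s)$. So no component of $B_1$ dominates the new base, and $\varphi_1$ is a Kummer fibration. This contradicts maximality.
\end{proof}

\subsection{Leading weights are hyperbolic}

\begin{pro}\label{pro:hyp}
Every leading weight of $N$ is hyperbolic.
\end{pro}

\begin{proof}
Let $\lambda$ be leading and not hyperbolic. By Proposition \ref{pro:sub}, $\nd(\alpha)=3\nu$. Let $\mathcal B$ be the set of prime divisors $\mathbf D\subset X'$ that dominate $S$ and satisfy $\nd(\alpha|_{\mathbf D_s})<3\nu-1$. By genericity it is $\Gamma$-invariant.

Suppose that an effective combination of elements of $\mathcal B$ and components of $B$ is movable. Its restriction to $X'_s$ vanishes by Lemma \ref{lem:mov}(1). So it is supported on $B$, and it is zero. Hence $\mathcal B$ is finite, and adding it to $B$ gives an invariant exceptional divisor $B_1$. For $\mathbf D\in\mathcal B$, Proposition \ref{pro:sub}, applied to the image of $\mathbf D$ in $X\times S$, gives $\nd(\beta_1|_{\mathbf D_s})<\nu$.

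We apply Theorem \ref{thm:flat} to the terminal variety $X'_s$ and the divisor $B_1\cap X'_s$. The product $\Pi$ is obtained from $A_1'\times Y_1$ by splitting $Y_1$ on a cover and taking small $\Q$-factorializations. We have just proved (H1).

For (H2), let $D$ be a pseudo-effective integral divisor on $W$, of degree zero on one of the four curve classes. Write its divisorial Zariski decomposition $D\equiv P+\sum a_jD_j$, with $P$ movable \cite{Bo}. Then $P$ and all $D_j$ have degree zero. For the class $\alpha^{d-1}H^{n-d}$, Lemma \ref{lem:mov}(1) gives $P=0$. For a class $\beta_i^\nu H^{n-\nu-1}$, genericity shows that the integral divisors $D$ and $D_j$ satisfy the vanishing in Lemma \ref{lem:mov}(2). So does $P$, and again $P=0$.

If some $D_j$ met $\tU$, its image would be a prime divisor of $X'_s$, outside $B_1$, on which $\nd(\alpha)<3\nu-1$. Since $s$ is very general, this divisor would spread out to an element of $\mathcal B$, which is absurd. This proves (H2).

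By Theorem \ref{thm:flat} and genericity, $\beta_1$ has zero component on every factor of $Y_1$. This contradicts Lemma \ref{lem:enlarge}.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $N_Y$ be the image of $N$ in $N^1(Y)$. It contains a big class, and the $\gamma_Y$ are isomorphisms in codimension one. So $d_1(\gamma_Y)$ is the spectral radius of $\gamma^*$ on $N_Y$. By Lemma \ref{lem:enlarge} with $B_1=B$, every leading weight of $N$ is a weight of $N_Y$. By \eqref{eq:radius}, the spectral radii on $N$ and $N_Y$ agree.

A leading weight is dominant, and it is hyperbolic by Proposition \ref{pro:hyp}. Its value at $a(\gamma^{\pm1})$ is therefore of the form $c\,\ell(\rho(\gamma))+\chi(\gamma)$ with $c\geq0$. This proves (1).

If $\Gamma$ has property (T), then $G$ has no quotient $\SO^0(1,m)$, since Kazhdan groups have bounded orbits on real hyperbolic spaces. So in both cases of (2), all eigenvalues of $\Gamma_0$ on $N$ have modulus one. As $\Gamma_0$ preserves a lattice in $N$, its image is virtually unipotent. This image is finite if $\Gamma$ has property (T) or $G$ is reductive.

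The $\gamma_Y$ then fix a big rational class. Since $h^1(\mathcal O_Y)=0$, they lie in a linear algebraic group acting faithfully on its ample model. This group is finite because $Y$ is not uniruled. Replacing $\Gamma_0$ by the image of the lifts that are trivial on $Y$ proves (2). \qed

\begin{proof}[Proof of Corollary \ref{cor:dim}]
The space $N^1(X)$ embeds equivariantly in the sum of $N^1(A)$, $N^1(Y)$ and the span of the components of $B$. A finite index subgroup acts trivially on the last two. So $G$ is locally a quotient of the Zariski closure of the linear parts of the $\gamma_A$, which acts on $\C^{\dim A}$. Finally, the map to $Y/F$ is $\Gamma_0$-invariant, so it is constant if there is a Zariski dense orbit.
\end{proof}

\section{Polarized actions on manifolds}\label{sec:smooth}

We prove Theorem \ref{thm:smooth}. Apply \S\ref{sec:generic} with $S$ a point and $N=V$. The representation $V$ preserves a salient cone, so it is proximal \cite{Be2}. It also preserves the non-zero polynomial $v\mapsto v^n$. The Zariski closure of $\Gamma$ in $\GL(V)$ is therefore semi-simple, and the highest weight is non-trivial on each simple factor. By assumption this weight is not hyperbolic. The cone $\cV$ spans $V$.

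Suppose that $K_X$ is not nef, and let $\tau$ contract a $K_X$-negative extremal ray. Let $E$ be a component of its exceptional locus, of dimension $e$, and let $f\geq1$ be the dimension of the general fiber of $\tau|_E$. The Ionescu--Wi\'sniewski inequality \cite{Wi} gives $n-e\leq f$.

After passing to a finite index subgroup, the Zariski closure $X_1$ of $\Gamma E$ is irreducible. Put $\nu_1=\nd(\beta_1|_{X_1})$ and $k=\nd(\alpha|_E)$. By genericity, $\nd(\alpha|_{\gamma E})=k$ for all $\gamma$. By Proposition \ref{pro:sub}, $\alpha$ is big on the generic linear section of $X_1$ of dimension $3\nu_1$. Its null locus is a proper closed subset, so it cannot contain the sections of all the $\gamma E$. Hence
\[
k\geq3\nu_1-\operatorname{codim}(E,X_1)\geq3\nu_1-f.
\]

On the other hand, the $\beta_i$ are positive on the ray, by genericity. Rescale them so that their differences are pulled back by $\tau$. If $h$ is ample on $\tau(E)$, then $\alpha+h$ is ample on $E$, so the polynomial
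\[
(t_1\beta_1+t_2\beta_2+t_3\beta_3)^k\,h^{e-k}\cdot E
\]
is non-zero. It has degree at most $\nu_1$ in each variable. It is divisible by $(t_1+t_2+t_3)^f$, because $\dim\tau(E)=e-f$. Thus $k-f\leq3(\nu_1-f)$, that is $k\leq3\nu_1-2f$. This contradiction shows that $K_X$ is nef.

Assume now that $K_X\equiv0$. Starting from the trivial Kummer fibration, the proofs of Proposition \ref{pro:hyp} and Lemma \ref{lem:enlarge} construct a morphism $\varphi_1\colon X\to(A_1/A'')/F_1$ with connected fibers, by which $V$ is pulled back. Since $V$ contains an ample class, $\varphi_1$ is an isomorphism. So $Y_1$ is a point, $A''=0$ and $B_1=0$. The cover $A_1\to X$ is \'etale in codimension one, hence \'etale because $X$ is smooth. \qed

\end{document}
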